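\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theor}{Theorem}
\newtheorem{propo}{Proposition}[section]
\newtheorem{lemma}[propo]{Lemma}
\newtheorem{defin}[propo]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\ep}{\epsilon}
\newcommand{\ind}{\mathbf 1}

\title{Coexistence for multitype contact processes: small patches\\
and a counterexample to Neuhauser's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lanchier proved that the multitype contact process on a two-scale graph has a
coexistence region of positive Lebesgue measure when the patch size $N$ is large.
A conjecture of Neuhauser predicts that this region has measure zero on the regular
lattice, which is the case $N=1$. We prove that the coexistence region has nonempty
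interior for every $N\ge3$ in every dimension $d$, except possibly for $(d,N)=(1,3)$,
and also for $N=1$ in every dimension $d\ge5$. The last result disproves the
conjecture: on $\Z^d$, the type with the larger ratio of birth rate to death rate need
not exclude the other. The conjecture also fails in every dimension for a suitable
finite neighborhood shared by the two types.
\end{abstract}

\section{Introduction}

The multitype contact process of Neuhauser \cite{N92} describes two species that
compete for the sites of $\Z^d$. A configuration $\eta$ assigns to each site the state
$0$ (empty), $1$ or $2$. Writing $n_i(x,\eta)$ for the number of nearest neighbors of
$x$ in state $i$, the transition rates are
\begin{equation}\label{mcp}
 c_{0\to i}(x,\eta)=B_i\,n_i(x,\eta),\qquad c_{i\to0}(x,\eta)=\delta_i,\qquad i=1,2.
\end{equation}
Neuhauser proved that, when $\delta_1=\delta_2$, a supercritical type excludes any
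competitor with a smaller birth rate; see \cite{MPV} for a complete convergence
theorem. She conjectured that, in general, the type with the larger ratio
$B_i/\delta_i$ wins. This is the prediction of the mean-field equations and of the
competitive exclusion principle, and it is Problem~1 in Durrett's survey \cite{D09}.
Stover \cite{S20} gave sufficient conditions, consistent with the conjecture, for one
type to survive, and the case of equal ratios was simulated in \cite{OD}. The
conjecture implies that coexistence is confined to a set of parameters of measure
zero. Open sets of coexistence have been obtained by changing the model, for example
by adding fires \cite{CD} or seasons \cite{CDL}, or by working on a tree \cite{CS}.

Lanchier \cite{L10} obtained such a set from the following \emph{two-scale graph}.
Given an odd integer $N$, partition $\Z^d$ into the \emph{patches}
$Nz+(-N/2,N/2)^d$, $z\in\Z^d$. Short edges join nearest neighbors in the same patch,
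and long edges join the centers of adjacent patches. Type $i$ gives birth onto empty
sites at rate $\beta_i$ through each short edge and at rate $B_i$ through each long
edge, and dies at rate $\delta_i$. For $N=1$ there are no short edges and the process
is \eqref{mcp}. We say that \emph{coexistence} occurs if there is a stationary
distribution, invariant under the translations in $N\Z^d$, under which both types
almost surely have positive density. The main result of \cite{L10}, Theorem~3 there,
is that the coexistence region has positive measure when $N$ is sufficiently large.
Its proof also takes $\delta_1/\delta_2$ small. Our first theorem dispenses with both
requirements.

\begin{theor}\label{patches}
Let $N\ge3$ and $(d,N)\ne(1,3)$. Then the coexistence region has nonempty interior,
and this interior contains points with $\delta_1=\delta_2$.
\end{theor}

The proof is short: two adjacent sites away from the center of a patch already make a
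refuge for type~2. It leaves the question of whether patches are needed at all. Our
main result is that they are not.

\begin{theor}[$N=1$]\label{lattice}
Let $d\ge5$. The coexistence region of the nearest neighbor process \eqref{mcp} has
nonempty interior. In particular, it contains points with
$B_1/\delta_1\ne B_2/\delta_2$, and Neuhauser's conjecture is false.
\end{theor}

The open set lies around a point where the two ratios have the same large value
$\lambda$ and the death rates are $1\pm\ep$, with $\ep$ small. The process is then
close to the voter model. Count the edges that touch type $i$, divide by $\delta_i$,
and take the difference between the two types. When $\lambda=\infty$ this quantity has
no drift, whatever the value of $\ep$. Pairs of adjacent empty sites produce a drift
of order $\ep^2/\lambda$, proportional to $\Gamma_d\,u(1-u)(1-2u)$, where $u$ is the
local density of type~1. The constant $\Gamma_d$, defined in \eqref{Gamma} below,
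involves three coalescing random walks. When it is positive, the rarer type is favored.
We prove the conclusion of Theorem~\ref{lattice} for every $d\ge3$ with $\Gamma_d>0$,
and we prove that $\Gamma_d>0$ for $d\ge5$. The cases $d=5,6,7$ use numerical values
of the lattice Green function.

The passage from a reaction-diffusion equation to a block construction goes back to
Durrett and Neuhauser \cite{DN94}. Averaging the reaction term over voter model
equilibria is the method of Cox, Durrett and Perkins \cite{CDP}. Their theorems do not
apply here, because the process has empty sites and the first order reaction term
vanishes. We use instead the perturbed test functions of \cite{PSV}.

The problem in \cite{D09} is posed on $\Z^2$ for a dispersal kernel common to the two
types. In that form it has a negative answer in every dimension.

\begin{theor}\label{range}
Let $d\ge1$, and define $n_i(x,\eta)$ in \eqref{mcp} using the neighborhood
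$x+\{\pm R^je_k:0\le j\le4,\ 1\le k\le d\}$. For all large odd $R$, the coexistence
region has nonempty interior.
\end{theor}

Theorems~\ref{patches} and~\ref{lattice} cover all but five pairs $(d,N)$. For
$(1,1)$ coexistence is impossible, by a simple interface argument given at the end of
the paper. We do not settle the pairs $(1,3)$, $(2,1)$, $(3,1)$ and $(4,1)$. For the
last two, it would suffice to show that $\Gamma_3$ and $\Gamma_4$ are positive.

\section{The process in finite volume}

This section applies to all the graphs above, with $N=1$ for the graph of
Theorem~\ref{range}. Construct the process from independent Poisson processes of
$i$-arrows on the directed edges and of $i$-death marks at the sites, $i=1,2$. Every
arrow and every mark preserves the order $2<0<1$ on the states, so the process is
monotone, as observed in \cite{S20}. We call a set of configurations $1$-increasing if
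it is increasing for this order, and $2$-increasing if it is decreasing. Fix a nonzero
vector $\ell\in N\Z^d$.

\begin{defin}
An $i$-block consists of a finite set $\Lambda$, an integer $T\ge1$, and an
$i$-increasing set $H$ of configurations that depends only on the sites in $\Lambda$
and forces type $i$ to be present in $\Lambda$. It has range $k$ if
$\Lambda\cap(\Lambda+j\ell)=\varnothing$ for all $j>k$. Its error is the largest
probability, over initial configurations in $H$, that the process with all sites
outside $\Lambda$ frozen in the other type is not in $(H+\ell)\cap(H-\ell)$ at
time $T$.
\end{defin}

\begin{lemma}\label{block}
For each $k$ there is $\varepsilon_k>0$ with the following property. Suppose that, for
$i=1,2$, there is an $i$-block $(\Lambda_i,T_i,H_i)$ with range $k$ and error less than
$\varepsilon_k$, and that some periodic configuration belongs to $H_i+j\ell$ for all
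$i$ and $j$. Then coexistence occurs at the given parameters and at all nearby ones.
\end{lemma}

\begin{proof}
The frozen processes are finite Markov chains, so the errors are continuous in the
parameters and the hypothesis is an open condition.

Start from the periodic configuration and fix $i$. For $j+n$ even, call $(j,n)$ closed
if $\eta_{nT_i}\in H_i+j\ell$ and the frozen process in $\Lambda_i+j\ell$, started from
this configuration, fails to reach $H_i+(j-1)\ell$ or $H_i+(j+1)\ell$ after $T_i$ units
of time. Given the past, such events have probability less than $\varepsilon_k$, and
they are independent for values of $j$ more than $k$ apart. By monotonicity,
$\eta_{nT_i}\in H_i+j\ell$ whenever $(j,n)$ is reached from level $0$ by an oriented
path of open sites. For $k$-dependent oriented percolation with $\varepsilon_k$ small,
the probability that $(0,2n)$ is reached has lower limit at least $19/20$
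\cite[Section~4]{D95}.

Hence both types are present in $\Lambda_1\cup\Lambda_2$ with probability at least
$4/5$ at all large multiples of $2T_1T_2$. The death rates being finite, this event has
probability bounded away from zero at all large times. Averaging over time and over a
period, and passing to a subsequential limit, gives a translation invariant stationary
distribution under which both types are present with positive probability. An absent
type never reappears, so the distribution conditioned on the presence of both types is
again stationary. By the ergodic theorem, a type that is present has positive density.
\end{proof}

\section{Proof of Theorem \ref{patches}}

Take $\delta_1=\delta_2=1$, $\beta_1=0$, $B_2=\beta_2=\beta$ and $B_1=\kappa\beta$,
with $\beta,\kappa\ge1$. To compute errors we may use the same death marks for both
types. Let $\ell=Ne_1$, $x_j=j\ell$ and $y_j=x_j+e_1$. Let $z_j=y_j+e_1$ if $N\ge5$,
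and $z_j=y_j+e_2$ if $N=3$ and $d\ge2$. Then $x_j,y_j,z_j$ is a path of short edges.
Both blocks below have range $3$. The configuration with 1's at the centers and 2's
elsewhere is the periodic configuration required by Lemma~\ref{block}.

\emph{Type 1.} Let $\Lambda_1=\{x_{-1},x_0,x_1,x_2\}$ and
$H_1=\{\eta(x_0)=\eta(x_1)=1\}$. When an empty site of $\Lambda_1$ is adjacent to a 1,
births of type~1 occur at rate at least $\kappa\beta$, while all other transitions have
total rate at most $4+16d\beta$. Fix $T_1$. With probability tending to one as
$\kappa\to\infty$, uniformly in $\beta$, every such site is filled by a 1 before the
next death mark or birth of type~2, and there is no such site at time $T_1$. On this
event $x_0$ and $x_1$ refill each other, while $x_{-1}$ and $x_2$ are taken for good
after their first death mark. The error is therefore at most $2e^{-T_1}+o(1)$. Fix
$T_1$, and then $\kappa$, to make it less than $\varepsilon_3$ for all $\beta\ge1$.

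\emph{Type 2.} Let $\Lambda_2=\{x_j,y_j,z_j:|j|\le1\}$. Say that pair $j$ is
\emph{held} if $\{y_j,z_j\}$ contains at least one 2 and no 1, and let $H_2$ be the
event that pair $0$ is held. Since $\beta_1=0$, a held pair is lost only if its last
particle dies before giving birth onto the other site. The probability that some held
pair is lost by time $T_2$ is thus at most $C(1+T_2)/\beta$.

Consider five consecutive unit time intervals. In the first, require a 2-arrow from
$z_0$ to $y_0$ and no death mark in $\Lambda_2$. Assign the other four to the successive
edges $(x,y)$ of the path $y_0,x_0,x_1,y_1,z_1$. In each of them, require that the only
death mark in $\Lambda_2$ is at $y$, and that the next arrow pointing to $y$ arrives
within the interval and is a 2-arrow from $x$. Arrows point to $y$ at total rate at most
$2d(\kappa+2)\beta$, so these requirements are met with probability at least
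$c\kappa^{-4}$, where $c>0$ does not depend on $\beta$. If pair $0$ is held at the
start, then pair $1$ is held at the end. The same construction, along the path
$y_0,x_0,x_{-1},y_{-1},z_{-1}$, works for pair $-1$. The error is at most
\[
 2(1-c\kappa^{-4})^{\lfloor T_2/5\rfloor}+C(1+T_2)/\beta ,
\]
which is less than $\varepsilon_3$ if $T_2$, and then $\beta$, are large.
Lemma~\ref{block} gives coexistence in a neighborhood of this point in $[0,\infty)^6$.
\qed

\section{The process with large birth rates}\label{large}

In this section $N=1$ and $d\ge3$. Set $M=2d$ and $a=M-1$. We code type~1, type~2 and
empty sites by $\sigma_y=1,-1,0$, and write $\sigma(t)$ for the configuration at time
$t$. Given $\nu\in(0,1)$ and a large integer $L$, take
\begin{equation}\label{param}
 \delta_1=1+\ep,\quad \delta_2=1-\ep,\quad B_i=\delta_i/\theta,
 \qquad\text{where}\quad \theta=\nu/L,\quad \ep=(\nu L)^{-1/2}.
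\end{equation}
Thus $\theta\ep^2=L^{-2}$, and $\ep^3\le\theta\le\ep^2$ for $L$ large. Exchanging the
two types changes the sign of $\ep$, which plays no role below if $\ep$ is read as
$|\ep|$ in the error terms.

Let $K\ge6$ be an integer and $\Lambda=[-4KL,4KL]^d$. We study the process frozen in
state $-1$ outside $\Lambda$ and started from a configuration with no empty site.
Constants $C$ do not depend on $K,\nu,L$, on the initial configuration, or on the
parameter $r$ introduced later.

The occupied sites dominate a contact process with birth rate $(1-\ep)/\theta$ and
death rate $1+\ep$, started with all sites occupied. Liggett and Steif \cite{LS} proved
that the upper invariant measure of the contact process on $\Z^d$, with birth rate
$\lambda\ge2$ per edge and death rate one, dominates the product measure with density
$1-2/\lambda$. Hence, for $L$ large,
\begin{equation}\label{holes}
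 \PP(\text{all sites of $A$ are empty at time }t)\le(6\theta)^{|A|}
 \qquad\text{for all $A$ and $t$}.
\end{equation}
In particular, the expected rate at which any given site changes is at most $C$.

Let $P$ be the operator that averages over the $M$ neighbors, let $P_t=e^{t(P-1)}$,
and let $p_t$ be the kernel of $P_t$. The letter $e$ denotes a neighbor of the origin.
Let $n^\pm_y$ be the number of neighbors of $y$ in state $\pm1$, and put
\begin{gather*}
 \zeta_y=\ind\{\sigma_y=0\},\qquad \omega_y=|\sigma_y|+\ep\sigma_y,\qquad
 f=P\sigma,\qquad \bar\sigma=\tfrac12(\sigma+f),\\
 \Delta_y=f_y-\sigma_y,\qquad v_y=\frac{\Delta_y}{1+\ep f_y},\qquad
 b_e=\frac{M(f_0+f_e)-\sigma_0-\sigma_e}{2a}.
\end{gather*}
So $\omega_y$ is the death rate at $y$, and $b_e$ is the average of $\sigma$ over the
$2a$ sites adjacent to the edge $\{0,e\}$.

Let $\tau_y$ denote translation by $y$, and $\nabla_e=\tau_e-1$. A local function is
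$O(\alpha)$ if all its translates, evaluated at $\sigma(t)$, have $L^1$ norm at most
$C\alpha$ for all $t$. The symbols $\nabla O(\alpha)$ and $\nabla^2O(\alpha)$ stand for
sums of boundedly many first and second differences of such functions. Let $\LL$ be the
generator of the unfrozen process. It agrees with that of the frozen process on
functions of the sites in $\Lambda$. We write $\phi\approx\psi$ if $\phi-\psi=\LL k$
for a local function $k$ with $|k|\le C$ and $k=O(\theta)$. All these local functions
depend on at most $C$ sites.

\begin{lemma}\label{correct}
Let $\psi$ be a bounded local function that does not depend on $\sigma_y$ in
\eqref{one}, and does not depend on $\sigma_0,\sigma_e$ in \eqref{two}. Then
\begin{align}
 \theta^{-1}\zeta_y\psi&\approx\frac{\omega_y\psi}{M(1+\ep f_y)}+O(\theta)
   =\frac{(1-\ep v_y)\psi}{M}+O(\theta),\label{one}\\
 \theta^{-1}\zeta_0\zeta_e\psi&\approx
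   \frac{(\zeta_0\omega_e+\zeta_e\omega_0)\psi}{2a(1+\ep b_e)}+O(\theta^2).\label{two}
\end{align}
Moreover, writing $\sigma_A=\prod_{y\in A}\sigma_y$, we have uniformly over $|A|\le3$
\begin{equation}\label{mono}
 \LL\sigma_A\approx(1-\ep^2)\sum_{y\in A}v_y\,\sigma_{A\setminus\{y\}}+O(\theta).
\end{equation}
\end{lemma}

\begin{proof}
Apply $\LL$ to $\zeta_y\psi/(M(1+\ep f_y))$. The site $y$ is emptied at rate
$\omega_y$. When it is empty and its neighbors are occupied, it is filled at rate
$M(1+\ep f_y)/\theta$. Every other term is bounded by $C\zeta_y$ or by
$C\theta^{-1}\zeta_y\zeta_z$ with $z\ne y$, and is $O(\theta)$ by \eqref{holes}. This
gives \eqref{one}, since $\omega_y/(1+\ep f_y)=1-\ep v_y$ when $\sigma_y\ne0$. For
\eqref{two}, apply $\LL$ to $\zeta_0\zeta_e\psi/(2a(1+\ep b_e))$ in the same way. Each
error term now involves one more empty site. Finally,
\[
 \LL\sigma_A=\sum_{y\in A}\sigma_{A\setminus\{y\}}
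 \Big(-\omega_y\sigma_y+\theta^{-1}\zeta_y\sum_{z\sim y}\omega_z\sigma_z\Big).
\]
Apply \eqref{one}. If $y$ and its neighbors are occupied, the bracket becomes
$\omega_y[(f_y+\ep)/(1+\ep f_y)-\sigma_y]=(1-\ep^2)v_y$.
\end{proof}

The next proposition identifies the drift. Define the cubic polynomials
\[
 \Phi_e=\Delta_0b_e\Big[\frac Ma(b_e-f_0)+b_e-\sigma_e\Big],\qquad
 \Phi=\sum_e\Phi_e,\qquad
 J_i=\frac{\Delta_0f_0(\sigma_{e_i}-\sigma_{-e_i})}{2M}.
\]

\begin{propo}\label{drift}
There is a function $h$ of the sites within distance $C$ of the origin such that
$|h|\le C$, $h=\bar\sigma_0+O(\ep)$ and
\[
 \LL h=((P-1)\bar\sigma)_0+\ep^2\sum_{i=1}^d\nabla_{e_i}J_i+\frac{2\Phi}{M^2L^2}
 +\nabla^2O(\ep)+\nabla O(\theta)+O(\theta^2).
\]
\end{propo}

\begin{proof}
For neighbors $y,z$ let
\[
 w_{yz}=\frac{\ind\{1\in\{\sigma_y,\sigma_z\}\}}{1+\ep}
       -\frac{\ind\{-1\in\{\sigma_y,\sigma_z\}\}}{1-\ep},
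 \qquad h^0=\frac1M\sum_ew_{0e}=\bar\sigma_0+O(\ep).
\]
It suffices to prove the formula for $h^0$ with $\approx$ in place of equality. The
denominators in $w$ cancel the speeds of the two types, and the two deaths on an edge
carrying both types cancel each other. This gives the exact identity
\[
 \LL w_{0e}=\theta^{-1}(j_{0,e}+j_{e,0})+\rho_e,
\]
where
\[
 j_{y,z}=\zeta_y\big(n^+_y\ind\{\sigma_z=-1\}-n^-_y\ind\{\sigma_z=1\}\big),\qquad
 \rho_e=-\zeta_0\sigma_e-\zeta_e\sigma_0+2a\theta^{-1}\zeta_0\zeta_eb_e .
\]

\emph{The terms $j$.} We have $\sum_ej_{0,e}=0$ and $j_{e,0}=\tau_ej_{0,-e}$. When the
neighbors of $0$ are occupied, $j_{0,-e}=\frac M2\zeta_0(f_0-\sigma_{-e})$. By
\eqref{one},
\[
 \frac1{M\theta}\sum_e(j_{0,e}+j_{e,0})=\frac1{M\theta}\sum_e\nabla_ej_{0,-e}
 \approx\frac1{2M}\sum_e\nabla_e\big[(1-\ep v_0)(f_0-\sigma_{-e})\big]+\nabla O(\theta).
\]
The part without $\ep v_0$ equals $\frac12((P^2-1)\sigma)_0=((P-1)\bar\sigma)_0$. In the
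other part, group $e$ with $-e$ and use $\nabla_e+\nabla_{-e}=-\nabla_e\nabla_{-e}$ to
obtain
\[
 -\frac\ep{2M}\sum_i\nabla_{e_i}\big[v_0(\sigma_{e_i}-\sigma_{-e_i})\big]+\nabla^2O(\ep).
\]
Now $v_0=\Delta_0-\ep\Delta_0f_0+O(\ep^2)$. The polynomial
$\Delta_0(\sigma_e-\sigma_{-e})$ is a combination of terms
$\sigma_y\sigma_e-\sigma_{-y}\sigma_{-e}=(\tau_{y+e}-1)\sigma_{-y}\sigma_{-e}$, so it
contributes $\nabla^2O(\ep)$. What remains is
$\ep^2\sum_i\nabla_{e_i}J_i+\nabla O(\ep^3)$, and $\ep^3\le\theta$.

\emph{The terms $\rho$.} By \eqref{two} and \eqref{holes},
\[
 \rho_e\approx\zeta_0\frac{b_e-\sigma_e}{1+\ep b_e}
   +\zeta_e\frac{b_e-\sigma_0}{1+\ep b_e}+O(\theta^2).
\]
The second term is a translate of the first with $e$ replaced by $-e$. Multiplying
\eqref{one} by $\theta$, we get
\[
 \frac1M\sum_e\rho_e\approx\frac{2\theta}{M^2}\,G+\nabla O(\theta)+O(\theta^2),\qquad
 G=\sum_e(1-\ep v_0)\frac{b_e-\sigma_e}{1+\ep b_e}.
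\]
Write $\phi\equiv\psi$ if
$\theta\phi\approx\theta\psi+\nabla O(\theta)+O(\theta^2)$. Bounded local functions are
then equivalent to their translates, so $\Delta_0\equiv0$. For $y\ne0$, \eqref{mono}
gives
\[
 (1-\ep^2)v_0(\sigma_y+\sigma_{-y})\equiv(1-\ep^2)(v_0\sigma_y+v_y\sigma_0)
 \equiv\LL(\sigma_0\sigma_y)\equiv0 .
\]
It follows that $\ep v_0\sum_eb_e\equiv0$ and $\ep v_0\sum_e\sigma_e\equiv0$. Reversing
the edges and using $2b_e-\sigma_0-\sigma_e=\frac Ma(\Delta_0+\Delta_e)$, we find
\[
 G\equiv\sum_e\Big[\frac Ma\,\frac{\Delta_0}{1+\ep b_e}
   -\ep v_0\frac{b_e-\sigma_e}{1+\ep b_e}\Big].
\]
Finally,
\begin{align*}
 \frac{\Delta_0}{1+\ep b_e}&=\Delta_0-\ep v_0b_e+\ep^2\Delta_0b_e(b_e-f_0)+O(\ep^3),\\
 -\ep v_0\frac{b_e-\sigma_e}{1+\ep b_e}
   &=-\ep v_0(b_e-\sigma_e)+\ep^2\Delta_0b_e(b_e-\sigma_e)+O(\ep^3).
\end{align*}
Therefore $G\equiv\ep^2\Phi$, and $\theta\ep^2=L^{-2}$ completes the proof.
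\end{proof}

We now average the cubic terms. Let $q(x,y,z)$ be the probability that no two of three
independent rate one simple random walks started at $x,y,z$ ever meet. Define a linear
form on homogeneous cubic polynomials by $[\sigma_x\sigma_y\sigma_z]=q(x,y,z)$. By
reflection symmetry, $[J_i]=0$. For $r\ge1$ let
\[
 m_t=P_r\bar\sigma(t).
\]
From now on, $o(1)$ denotes a quantity that tends to zero as $L\to\infty$ and then
$r\to\infty$, with $K$ and $\nu$ fixed. Let $\mathcal F_t$ be the filtration of the
process.

\begin{lemma}\label{replace}
Let $\phi$ be one of $\Phi,J_1,\dots,J_d$. Uniformly in $t$ and
$\|y\|_\infty\le3KL+1$,
\[
 \E\,\Big|\E\big(\tau_y\phi(\sigma(t+r))\mid\mathcal F_t\big)
   +[\phi]\,m_t(y)(1-m_t(y)^2)\Big|=o(1).
\]
\end{lemma}

\begin{proof}
Up to $O(\theta)$, a cubic monomial equals $\sigma_A$ with $|A|=1$ or $3$. Let $A_s$ be
the system of annihilating random walks started from $A$, and let $\mathcal A$ be its
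generator. By \eqref{mono}, there are bounded functions $k_B=O(\theta)$ with
$\LL(\sigma_B+k_B)=\mathcal A\sigma_B+O(\ep)$, where $\mathcal A$ acts on $B$. Apply
Dynkin's formula on $[t,t+r]$ to
\[
 s\longmapsto\sum_B\PP(A_{t+r-s}=B)\,(\sigma_B+k_B)(\sigma(s)).
\]
Sets $B$ that come within distance $C$ of $\Lambda^c$ contribute at most $C$ to the
expected drift, and their total weight vanishes as $L\to\infty$. Hence
$\E(\sigma_A(t+r)\mid\mathcal F_t)$ equals $\sum_B\PP(A_r=B)\,\sigma_B(t)$ up to an
error $C(1+r)\ep+o(1)$ in $L^1$.

By transience, the walks collide after time $\sqrt r$ with probability $o(1)$. At that
time they are within distance $r^{1/3}$ of $y$ with probability $1-o(1)$. For such
points $z$, the kernels $p_{r-\sqrt r}(\cdot-z)$ and $p_r(\cdot-y)$ are at $\ell^1$
distance $o(1)$. Also $P_r\sigma(t)=m_t+o(1)$. So each surviving walk contributes a
factor $m_t(y)+o(1)$. A monomial $\psi$ therefore yields
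$[\psi]m_t(y)^3+(1-[\psi])m_t(y)+o(1)$. The coefficients of $\phi$ add up to zero, and
the lemma follows.
\end{proof}

Let $\gamma=2[\Phi]/M^2$ and $F(m)=-\gamma m(1-m^2)$. Let $\bar m$, with values in
$[-1,1]$, solve
\[
 \partial_t\bar m=(P-1)\bar m+L^{-2}F(\bar m)\quad\text{on }\Z^d,\qquad\bar m_0=m_0 .
\]

\begin{propo}\label{hydro}
Fix $T\ge1$. There is $C=C(d,T)$ such that, uniformly in $t\le TL^2$ and
$\|x\|_\infty\le3L$,
\[
 \E\big(|m_t(x)-\bar m_t(x)|-C/K\big)^+\le C\nu+o(1).
\]
\end{propo}

\begin{proof}
Let $\chi(y)=\chi_0(y/KL)$, where $\chi_0$ is smooth, takes values in $[0,1]$, equals
one on $[-2,2]^d$ and vanishes outside $[-3,3]^d$. Fix $x\in\Lambda'=[-KL,KL]^d$ and
$t\le TL^2$. For $0\le s\le t$ put
\[
 \varphi_s(y)=\chi(y)\,p_{\varrho}(y-x),\qquad \varrho=t-s+r .
\]
The standard bounds $\|\nabla^kp_\varrho\|_1\le C\varrho^{-k/2}$ and
$\|p_\varrho\|_\infty\le C\varrho^{-d/2}$, together with Chebyshev's inequality, give
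for $r\le L^2$
\begin{gather*}
 \|\nabla\varphi_s\|_1\le C\varrho^{-1/2},\qquad
 \|\nabla^2\varphi_s\|_1+\|\partial_s\varphi_s\|_1\le C\varrho^{-1},\qquad
 \|\varphi_s\|_2^2\le C\varrho^{-d/2},\\
 \|(\partial_s+P-1)\varphi_s\|_1\le\frac C{KL\sqrt\varrho},\qquad
 \|\varphi_s-p_\varrho(\cdot-x)\|_1\le\frac C{K^2}.
\end{gather*}
Apply Dynkin's formula to $\sum_y\varphi_s(y)\tau_yh(\sigma(s))$, insert
Proposition~\ref{drift}, and sum by parts. The errors are as follows.
\begin{enumerate}
\item The martingale has second moment at most
 $C\int_0^t\|\varphi_s\|_2^2\,ds\le Cr^{-1/2}$.
\item Replacing $h$ by $\bar\sigma_0$, and the term $\nabla^2O(\ep)$, cost at most
 $C\ep\log L$ in $L^1$.
\item The terms $\nabla O(\theta)$ and $O(\theta^2)$ cost at most
 $C\theta L+C\theta^2L^2\le C\nu$ in $L^1$.
\item The term containing $(\partial_s+P-1)\varphi_s$, and the removal of $\chi$ from
 the terms that remain, cost at most $C/K$, deterministically.
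\end{enumerate}
The terms with $\Phi$ and $J_i$ have the form
$\int_0^t\sum_y\psi_s(y)\tau_y\phi(\sigma(s))\,ds$, with
$\|\psi_s\|_1\le CL^{-2}$ and $\|\psi_s\|_1\le C\ep^2\varrho^{-1/2}$ respectively. Times
$s\le r$ contribute $o(1)$. For $s>r$, let $Z_s$ be the integrand minus its conditional
expectation given $\mathcal F_{s-r}$. Then $\E Z_sZ_{s'}=0$ when $|s-s'|\ge r$, so
\[
 \E\Big(\int_r^tZ_s\,ds\Big)^2\le Cr\int_0^t\|\psi_s\|_1^2\,ds
 \le Cr\,(L^{-2}+\ep^4\log L)=o(1).
\]
Since $\int_0^t\|\psi_s\|_1\,ds\le C/\nu$, Lemma~\ref{replace} evaluates the conditional
expectations up to $o(1)$. The terms $J_i$ disappear because $[J_i]=0$. After shifting
time by $r$ in the term with $\Phi$, we obtain
\[
 \Big|m_t(x)-P_tm_0(x)-L^{-2}\int_0^tP_{t-s}F(m_s)(x)\,ds\Big|\le\frac CK+W_t(x),
\]
where $W\ge0$ and $\E W_t(x)\le C\nu+o(1)$ uniformly in $t\le TL^2$ and $x\in\Lambda'$.

Set $W=0$ outside $\Lambda'$ and $V_t=C/K+W_t+2\cdot\ind_{\Z^d\setminus\Lambda'}$. Since
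$F$ is Lipschitz on $[-1,1]$, the function $D_t=|m_t-\bar m_t|$ satisfies
$D_t\le V_t+CL^{-2}\int_0^tP_{t-s}D_s\,ds$ on all of $\Z^d$. Iterating gives
\[
 D_t\le V_t+CL^{-2}e^{CT}\int_0^tP_{t-s}V_s\,ds .
\]
For $\|x\|_\infty\le3L$ we have $P_{t-s}\ind_{\Z^d\setminus\Lambda'}(x)\le C/K^2$, and
the result follows.
\end{proof}

\section{Three coalescing random walks}

It remains to find the sign of $\gamma$. We keep $d\ge3$, $M=2d$ and $a=M-1$. Let
$\bar q_0$ be the average of $q(0,y,z)$, and $\bar q_1$ the average of $q(x,y,z)$, over
distinct neighbors $x,y,z$ of the origin. Define
\begin{equation}\label{Gamma}
 \Gamma_d=\alpha_1\bar q_1-\alpha_0\bar q_0,\qquad
 \alpha_1=(M-2)(2M^2+M-2),\qquad \alpha_0=M(2M^2+M-6).
\end{equation}

\begin{lemma}\label{gamma}
We have $\gamma=\Gamma_d/(2M^2a^2)$.
\end{lemma}

\begin{proof}
Let $X$ be the average of $\sigma$ over the neighbors of $0$ other than $e$, and $Y$ the
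average over the neighbors of $e$ other than $0$. Then
\[
 4aM\Phi_e=(aX+\sigma_e-M\sigma_0)(X+Y)(X+(2a+1)Y-2M\sigma_e).
\]
The form $[\cdot]$ vanishes on monomials with a repeated site and is invariant under
the exchange of $(\sigma_0,X)$ with $(\sigma_e,Y)$. Expanding,
\[
 4M[\Phi_e]=[X^3]+(4a+3)[X^2Y]-(4a+5)[\sigma_eX^2]-4M[\sigma_0XY]
 +[\sigma_0X^2]+\frac{4M^2}a[\sigma_0\sigma_eX].
\]
By the symmetries of the lattice,
\[
 [\sigma_0\sigma_eX]=\bar q_0,\quad[\sigma_0X^2]=\frac{a-1}a\bar q_0,\quad
 [\sigma_eX^2]=\frac{a-1}a\bar q_1,\quad[X^3]=\frac{(a-1)(a-2)}{a^2}\bar q_1 .
\]
The function $q$ is harmonic at triples of distinct points, meaning that it equals its
average over the $3M$ possible jumps. Applied to the triples in $\bar q_0$ and
$\bar q_1$, this gives
\[
 a[\sigma_eX^2]+2a[\sigma_0XY]=3M\bar q_0,\qquad
 a[X^2Y]+[\sigma_0X^2]=M[\sigma_eX^2].
\]
Substituting,
$4Ma^2[\Phi_e]=(a-1)(2a^2+5a+1)\bar q_1-M(2a^2+5a-3)\bar q_0=\Gamma_d$. Sum over $e$.
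\end{proof}

Let $g(x)$ be the probability that a walk started at $x$ hits the origin. We write
$g_1,g_2,g_3,g_{11},g_{21},g_{111}$ for its values at $e_1$, $2e_1$, $3e_1$, $e_1+e_2$,
$2e_1+e_2$ and $e_1+e_2+e_3$. The average of $g(y-z)$ over distinct neighbors $y,z$ of
the origin is $\bar g=(Mg_1-1)/a$.

Let $c(x,y,z)$ be the probability that three coalescing walks all merge, and let
$\bar c_0,\bar c_1$ be its averages over the same triples as $\bar q_0,\bar q_1$. The
function $c$ is harmonic at triples of distinct points, and $c(x,x,z)=g(x-z)$. Counting
the pairs that merge gives $q=1-g(x-y)-g(y-z)-g(x-z)+2c$. Hence
\begin{equation}\label{Gc}
 \tfrac12\Gamma_d=4M^2g_1-2M-4-(\alpha_0\bar c_0-\alpha_1\bar c_1).
\end{equation}

\begin{lemma}\label{root}
We have $c(x,y,z)\le\sqrt{g(x-y)\,g(y-z)\,g(x-z)}$.
\end{lemma}

\begin{proof}
The two sides agree when two of the points coincide. At distinct points, the right side
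is superharmonic in each variable, by the Cauchy--Schwarz inequality and the
harmonicity of $g$ away from the origin. Stop the walks at their first collision, and
note that $c$ is the expectation of its value at that time, on the event that a
collision occurs.
\end{proof}

\begin{propo}\label{sign}
We have $\Gamma_d>0$ for all $d\ge5$.
\end{propo}

\begin{proof}
\emph{A general bound.} Fix $e$, and consider the $a^2$ pairs $(z,z')$ with $z\sim0$,
$z\ne e$, $z'\sim e$ and $z'\ne0$. The $a-1$ pairs with $z'=z+e$ contribute at most
$a\bar c_0$ to the sum of $c(0,z,z')$. Let $\Sigma$ be the sum over the other pairs.
Harmonicity at the triples in $\bar c_0$ and $\bar c_1$ gives
\[
 (3M-2)\bar c_0-(M-2)\bar c_1\le2g_1+2\bar g+2\Sigma/a,\qquad\bar c_0-M\bar c_1\le0 .
\]
Over the pairs in $\Sigma$, the harmonicity of $g$ and the bound $g_2\le g_1$ give
\[
 \sum g(z')\le S_2:=(M-2)(Mg_1-1)+g_1,\qquad
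 \sum g(z-z')=S_3:=(M^2-2M+3)g_1-M .
\]
So $\Sigma\le\sqrt{g_1S_2S_3}$, by Lemma~\ref{root} and Cauchy--Schwarz. Add the two
inequalities with the positive weights $\frac13a(2M+3)$ and $\frac23a(2M+3)-3M$. The
left side becomes $\alpha_0\bar c_0-\alpha_1\bar c_1+\frac13(M^2-M+6)\bar c_1$, so
\eqref{Gc} yields
\begin{equation}\label{first}
 \tfrac34\Gamma_d\ge M-3-3g_1+2S_3-(2M+3)\sqrt{g_1S_2S_3}.
\end{equation}
The function $t\mapsto2t^2-\mu t$ decreases on $[0,1]$ when $\mu\ge4$. Therefore
\eqref{first} remains true if $g_1$ is replaced throughout by an upper bound for which
$S_3\le1$ and $(2M+3)\sqrt{g_1S_2}\ge4$. Both upper bounds used below have these
properties.

\emph{The case $d\ge8$.} Let $u_n$ be the probability that the discrete time walk is at
its starting point after $2n$ steps. Then $u_n=\E\xi^{2n}$, where
$\xi=d^{-1}\sum_i\cos U_i$ and the $U_i$ are independent uniform angles. Integration by
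parts and Jensen's inequality give
\[
 u_{n+1}=\frac{2n+1}d\,\E\Big[\xi^{2n}\Big(1-\frac1d\sum_i\cos^2U_i\Big)\Big]
 \le\frac{2n+1}d(u_n-u_{n+1}).
\]
Thus $(d-2)u_{n+1}\le(2n+1)u_n-(2n+3)u_{n+1}$, and $(d-2)\sum_{n\ge4}u_n\le7u_3$. We have
$u_1=1/M$, $u_2=3(M-1)/M^3$ and $u_3=(15M^2-45M+40)/M^5$. For $M\ge16$ it follows that
\begin{align*}
 \frac1{1-g_1}=\sum_nu_n&\le1+\frac1M+\frac3{M^2}-\frac3{M^3}+\frac{M+10}{M-4}\,u_3\\
 &\le1+\frac1M+\frac4{M^2}+\frac7{M^3}+\frac{19}{M^4}\le\frac1{1-M^{-1}-3M^{-2}} .
\end{align*}
The second inequality is equivalent to $M^4-9M^3-126M^2+334M-400\ge0$. So
$g_1\le(M+3)/M^2$, and \eqref{first} becomes, with $x=1/M$,
\[
 \frac{3\Gamma_d}{4\sqrt M}\ge\frac{M-1-9x+9x^2}{\sqrt M}
 -\sqrt{(12+16x-21x^2-9x^3+27x^4)(1+27x^3)} .
\]
For $M\ge16$ the first term increases with $M$ and the square root decreases. At $M=16$
they equal $3.618\ldots$ and $3.605\ldots$, so $\Gamma_d>0$.

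\emph{The case $d=7$.} Here $g_1=0.08584\ldots$ \cite[Section~5.9]{F}. With the upper
bound $0.0859$ we have $S_2=2.5171$ and $S_3=0.6889$, and \eqref{first} gives
$\frac34\Gamma_7\ge12.12-11.97>0$.

\emph{The cases $d=5,6$.} We follow the walks for one more step. Let $c_1,\dots,c_7$ be
the values of $c$ at
\begin{gather*}
 (0,e_1,e_2),\quad(0,e_1,-e_1),\quad(e_1,e_2,e_3),\quad(e_1,-e_1,e_2),\\
 (0,e_1,e_2+e_3),\quad(0,e_1,e_2-e_1),\quad(0,e_1,2e_2).
\end{gather*}
Then $a\bar c_0=(M-2)c_1+c_2$ and $a\bar c_1=(M-4)c_3+3c_4$. Harmonicity at these seven
triples gives
\begin{align*}
 (3M-2)c_1-(M-4)c_3-2c_4-2(M-4)c_5-2c_6-2c_7&=2g_1+2g_{11},\\
 3Mc_2-(M-2)c_4-2(M-2)c_6&\le2g_1+2g_2+2\sqrt{g_1g_2g_3},\\
 c_1-Mc_3+2c_5&\le0,\\
 2c_1+c_2-3Mc_4+2c_6+2c_7&\le0,\\
 (3M-3)c_5-2c_1-2c_3&\le g_{11}+g_{111}+R_5,\\
 (3M-1)c_6-c_1-c_2-c_4-c_7&\le g_{11}+g_{21}+R_6,\\
 (3M-1)c_7-c_1-c_4-c_6&\le g_2+g_{21}+R_7 .
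\end{align*}
The second line uses Lemma~\ref{root} at $(0,e_1,-2e_1)$, and the next two discard
nonnegative terms. In the last three lines, the jumps that bring a walk closer to one
of the other two are written out. For each walk, the sum over its remaining jumps is
bounded by Lemma~\ref{root} and Cauchy--Schwarz, and the resulting sums of $g$ are
computed by harmonicity. With
\begin{gather*}
 A=Mg_1-1-g_{11},\quad B=Mg_{11}-2g_1,\quad C=Mg_{111}-3g_{11},\\
 D=Mg_{21}-g_{11}-g_2,\quad E=Mg_2-g_1-g_{21},
\end{gather*}
this gives
\begin{align*}
 R_5&=\sqrt{g_{111}(A-g_{11})(B-g_{111})}+\sqrt{g_{11}(A-g_{11})C}
      +\sqrt{g_1(B-g_{111})C},\\
 R_6&=\sqrt{g_{21}(A-g_2)(B-g_{21})}+\sqrt{g_{11}AD}+\sqrt{g_1BD},\\
 R_7&=\sqrt{g_{21}AE}+\sqrt{g_2AD}+\sqrt{g_1DE}.
\end{align*}
Now $g(x)=G(x)/G(0)$, where $G(x)=d\int_0^\infty e^{-ds}\prod_iI_{|x_i|}(s)\,ds$ is the
Green function and $I_n$ is the modified Bessel function. See \cite[Appendix~A]{HSS} for
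the evaluation of these integrals. To within $10^{-5}$,
\[
\begin{array}{c|cccccc}
 d&g_1&g_{11}&g_2&g_{111}&g_{21}&g_3\\\hline
 5&0.13518&0.04100&0.02379&0.01924&0.01209&0.00597\\
 6&0.10472&0.02433&0.01327&0.00901&0.00523&0.00223
\end{array}
\]
The next table gives upper bounds on the seven right sides, and the weights with which
we add the seven relations.
\[
\begin{array}{ll|ccccccc}
 d=5&\text{bound}&0.3525&0.327&0&0&0.147&0.134&0.102\\
    &\text{weight}&64&7.5&67&11.5&23.5&8&4\\\hline
 d=6&\text{bound}&0.259&0.240&0&0&0.076&0.067&0.047\\
    &\text{weight}&95&9&110&14&40&10&5
\end{array}
\]
The sums are
\begin{align*}
 1823c_1+228.5c_2-1101c_3-545c_4+0.5c_5+3c_6+3c_7&\le29.95&&(d=5),\\
 3273c_1+328c_2-2160c_3-799c_4+20c_5+3c_6+3c_7&\le30.71&&(d=6).
\end{align*}
We have $(\alpha_0,\alpha_1)=(2040,1664)$ and $(3528,2980)$ respectively, so each left
side dominates $\alpha_0\bar c_0-\alpha_1\bar c_1$ coefficient by coefficient. Since
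$4M^2g_1-2M-4$ exceeds $30.06$ and $32.31$ respectively, \eqref{Gc} shows that
$\Gamma_5$ and $\Gamma_6$ are positive.
\end{proof}

\section{Proof of Theorems \ref{lattice} and \ref{range}}

We return to the parameters \eqref{param}. Let $Q=[-L,L)^d\cap\Z^d$ and $\ell=2Le_1$.
Let $H_i$ be the set of configurations in which type $i$ occupies at least a fraction
$\rho$ of $Q$.

\begin{propo}\label{main}
Let $d\ge3$ and $\Gamma_d>0$. There are integers $T,K$ and a number $\rho\in(0,1/2)$
such that, for every $\varepsilon>0$, one can choose $\nu$ and $L$ so that both blocks
$(\Lambda,TL^2,H_i)$, $i=1,2$, have error less than $\varepsilon$.
\end{propo}

\begin{proof}
By the remark following \eqref{param}, it suffices to treat $i=1$. By monotonicity, we
may start with $\sigma=1$ on a set $A\subset Q$ of size $\lceil\rho|Q|\rceil$ and
$\sigma=-1$ elsewhere. The function $u=(1+\bar m)/2$ solves
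\[
 \partial_tu=(P-1)u+2\gamma L^{-2}u(1-u)(1-2u),\qquad u_0=\tfrac12P_r(1+P)\ind_A,
\]
and $\gamma>0$ by Lemma~\ref{gamma}. The local central limit theorem provides constants
$c_*,C_*>0$, depending only on $d$, such that for $L$ large
\[
 P_tu_0\le C_*\rho\quad\text{for }t\ge L^2,\qquad
 P_{TL^2}u_0\ge c_*T^{-d/2}\rho\quad\text{on }[-3L,3L]^d .
\]
Choose $T$ with $c_*T^{-d/2}e^{\gamma(T-3)/2}\ge2$, and then $\rho<1/2$ with
$C_*\rho e^{\gamma T}\le1/4$. The function $2u(1-u)(1-2u)$ is at least $-u$ on $[0,1]$
and at least $u/2$ on $[0,1/4]$. Let $b(0)=0$, with $b'=-\gamma L^{-2}$ up to time
$L^2$ and $b'=\gamma L^{-2}/2$ afterwards. Then $e^{b(t)}P_tu_0$ is a subsolution up to
time $TL^2$. By the comparison principle, $u_{TL^2}\ge2\rho$ on $[-3L,3L]^d$.

Fix $K$ so that $C/K\le\rho/2$ in Proposition~\ref{hydro}. By \eqref{holes}, the
fraction of 1's in $Q\pm\ell$ at time $TL^2$ differs by $o(1)$ in $L^1$ from the average
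of $(1+m_{TL^2})/2$ over that box. Proposition~\ref{hydro} and Markov's inequality show
that the error of the block is at most $C\nu/\rho+o(1)$. Take $\nu$ small, then $r$
large, then $L$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lattice}]
By Proposition~\ref{sign}, we may apply Proposition~\ref{main} with
$\varepsilon=\varepsilon_{8K}$. The blocks have range $8K$, and the checkerboard of 1's
and 2's belongs to all translates of $H_1$ and $H_2$. Lemma~\ref{block} gives an open
set of parameters with coexistence. An open set is not contained in the surface
$B_1/\delta_1=B_2/\delta_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{range}]
Take the parameters and the blocks of the previous proof in dimension $5d$. Let
$\pi:\Z^{5d}\to\Z^d$ be the linear map that sends the basis vectors to the vectors
$R^je_k$, the first one going to $R^4e_1$. For $R>8KL+2$, the map $\pi$ is injective on
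$\Lambda$ together with its outer boundary. It therefore identifies the frozen processes
in $\Lambda$ and in $\pi(\Lambda)$, and the image blocks have the same errors. The first
coordinate is at most $8KLR^4$ in absolute value on $\pi(\Lambda)$, and
$\pi(\ell)=2LR^4e_1$, so the image blocks have range $8K$. For odd $R$, the map $\pi$
preserves the parity of the sum of the coordinates. The checkerboard on $\Z^d$ thus
satisfies the last hypothesis of Lemma~\ref{block}, and the theorem follows.
\end{proof}

Finally, here is why coexistence is impossible when $d=N=1$. Count the changes of type
along the sequence of particles in $[-n,n]$. This number increases only through births
from outside the interval, hence at a rate bounded in $n$. It decreases at the death of
any particle whose two neighbors in the sequence are both of the other type. Under a
translation invariant stationary distribution, the expected number of such particles is
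therefore bounded in $n$, so there are none. But if both types have positive density,
such a particle is present at time one with positive probability.

\end{document}
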